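\documentclass[11pt]{amsart}

\usepackage[a4paper,margin=1.08in]{geometry}
\usepackage{amsmath,amssymb,mathtools}
\usepackage{microtype}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ex}{\operatorname{ex}}
\newcommand{\Nm}{\operatorname{Nm}}
\newcommand{\sd}{\mathbin{\triangle}}

\title{The Tur\'an number of the eight-cycle in the hypercube}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Chung proved in 1992 that a subgraph of the hypercube $Q_n$ with no cycle
of length eight has $O(n^{3/4}2^n)$ edges.  We show that this order of
magnitude is attained, and we determine $\ex(Q_n,C_8)$ within a factor
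$\sqrt2+o(1)$.  In a single Boolean edge-layer we obtain the exact
asymptotics: if $r$ and $n-r$ grow faster than $n^{1/4}$, then a largest
$C_8$-free subgraph of the $r$th edge-layer keeps a proportion
$(1+o(1))\max\{r,n-r\}^{-1/4}$ of its edges.

The construction labels the coordinates in such a way that every
common-stem link is a subgraph of one prescribed graph.  It also shows
that the hypercube Tur\'an number of the subdivision of $K_{s,t}$ equals
$2^n\sqrt{\ex(n,K_{s,t})}$ up to a factor $O(\sqrt{\log n})$, and that
it is $\Theta(n^{1-1/(2s)}2^n)$ when $t>(s-1)!$.

As applications, we determine the order of the multicolour Ramsey number
of $C_8$ in the hypercube and of the largest size of a subgraph of $Q_n$
with girth at least twelve.
\end{abstract}

\maketitle

\section{Introduction}

The \emph{hypercube} $Q_n$ is the graph on the subsets of $[n]$ in which
two sets are adjacent when their symmetric difference is a single
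element.  That element is the \emph{direction} of the edge.  The
\emph{Boolean edge-layer} $L_r(n)$ is the subgraph induced by the sets of
sizes $r-1$ and $r$.  For graphs $\Gamma$ and $F$, let $\ex(\Gamma,F)$ be
the largest number of edges in an $F$-free subgraph of $\Gamma$, and write
$\ex(n,F)=\ex(K_n,F)$.

Erd\H{o}s \cite{Erdos} raised the problem of determining
$\ex(Q_n,C_{2\ell})$.  For three cycles the answer is a positive
proportion of $e(Q_n)=n2^{n-1}$.  For $C_4$ one can take alternate
edge-layers, and for $C_6$ there are constructions of Chung \cite{Chung}
and Conder \cite{Conder}.  Grebennikov and Marciano \cite{GM} settled the
case of $C_{10}$ by adapting the daisy-free hypergraphs of Ellis, Ivan
and Leader \cite{EIL}.  Peji\'c \cite{Pejic} raised the proportion for
$C_{10}$ to $1/8$.  Feng \cite{Feng} obtained denser daisy-free
hypergraphs, and denser induced $C_6$-free subgraphs of edge-layers, by
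prescribing determinant values over $\F_5$.

For every other even cycle the proportion tends to zero, by theorems of
Chung \cite{Chung} and of F\"uredi and \"Ozkahya \cite{FO}; Conlon
\cite{Conlon} gave a unified proof.  To our knowledge, the order of
magnitude has not been determined for any of these cycles.  For the
shortest of them, the bounds we know of are
\begin{equation}\label{eq:old}
 c\,n^{4/7}2^n\le\ex(Q_n,C_8)\le C\,n^{3/4}2^n .
\end{equation}
The upper bound is Chung's.  The lower bound is the standard
probabilistic one, which uses only that each edge lies in $O(n^3)$
eight-cycles.  We prove that Chung's exponent is the correct one.

\begin{theorem}[The eight-cycle]\label{thm:cube}
As $n\to\infty$,
\[
 \bigl(2^{-3/4}-o(1)\bigr)n^{3/4}2^{n-1}
 \le\ex(Q_n,C_8)\le
 \bigl(2^{-1/4}+o(1)\bigr)n^{3/4}2^{n-1}.
\]
\end{theorem}

The two constants differ by a factor $\sqrt2$, and we do not close this
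gap.  Within a single edge-layer, however, our construction is
asymptotically optimal.

\begin{theorem}[Exact asymptotics in an edge-layer]\label{thm:layer}
Suppose that $r=r(n)$ satisfies $\min\{r,n-r\}/n^{1/4}\to\infty$.  Then
\[
 \ex\bigl(L_r(n),C_8\bigr)
 =\bigl(1+o(1)\bigr)\,\frac{e(L_r(n))}{\max\{r,n-r\}^{1/4}} .
\]
\end{theorem}

Some restriction on $r$ is necessary: keeping one edge at each $r$-set
gives a forest with a proportion $1/r$ of the edges.

To explain the construction, we first describe what it has to achieve.
Let $H$ be a subgraph of $Q_n$ and let $X\subseteq[n]$.  The \emph{link}
$H(X)$ is the graph on $[n]$ in which $ab$ is an edge when
\[
 X\sd\{a\},\qquad X\sd\{a,b\},\qquad X\sd\{b\}
\]
is a path in $H$.  As for a daisy, we call $X$ the \emph{stem}.  A
four-cycle in a link gives an eight-cycle in $H$, and Chung's bound
follows by applying $\ex(n,C_4)=O(n^{3/2})$ to every link.  To attain
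that bound, a typical link must be a dense $C_4$-free graph.  The links
cannot be chosen separately, since each edge of $Q_n$ affects $2(n-1)$ of
them.

In the daisy-free constructions of \cite{EIL,Feng}, the stem is made
harmless by passing to the quotient by its span.  We arrange instead that
the stem acts on a fixed graph by relabelling its vertices.

\smallskip
\noindent\textbf{The input graph.}
An \emph{$(N,q)$-split} is a graph whose vertices are divided into $N$
parts of size $q$, with exactly one edge between any two parts and no
edge inside a part.  This is a normalized form of a notion studied by
Axenovich and Martin \cite{AM}.  We identify the parts with the sets
$\{\beta\}\times\Z_q$ for $\beta\in[N]$, and we write the edge between
the parts $\alpha$ and $\beta$ as
\begin{equation}\label{eq:split-edge}
 \bigl\{(\alpha,B(\beta,\alpha)),\ (\beta,B(\alpha,\beta))\bigr\}.
\end{equation}

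\smallskip
\noindent\textbf{The retention rule.}
Suppose that $n=Nq$, and identify the coordinates with the vertices of an
$(N,q)$-split $G$.  We retain the edge $\{S,S\cup\{b\}\}$ of $L_r(n)$,
where $b=(\beta,x)$, when
\[
 x=\sum_{\substack{(\alpha,y)\in S\\ \alpha\ne\beta}}B(\alpha,\beta).
\]
If $S$ consists of a stem and one further element, then the stem
contributes an amount that depends only on $\beta$.  Thus the stem merely
translates each part of $G$.  This leads to the following theorem.

\begin{theorem}[Prescribed links]\label{thm:links}
Let $G$ be an $(N,q)$-split and let $1\le r\le n\le Nq$.  Then the edges
of $L_r(n)$ can be partitioned into $q$ subgraphs such that every link of
each of them is, apart from isolated vertices, isomorphic to a subgraph
of $G$.
\end{theorem}

There are $C_4$-free splits with $N=q^3$, and this gives the exponent
$3/4$.  Theorem \ref{thm:layer} needs a refinement of the rule, based on
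proper edge-colourings of small cubes.

Colourings of $Q_n$ by linear functions of the remaining coordinates go
back to \cite{Chung,Conder}; see also \cite{AKS}.  The splits that we use
are not new either.  Axenovich and Martin \cite{AM} found $C_4$-free
splits of the right order and introduced the random partition used in
Lemma \ref{lem:random}.  Taranchuk and Timmons \cite{TT} obtained
asymptotically optimal $C_4$-free splits from unitary polarity graphs,
and Byrne, Tait and Timmons \cite{BTT} treated complete bipartite graphs.
We include short proofs of the versions we need.  Our contribution is the
passage from splits to the hypercube.

We next state a more general consequence.  Let $F'$ denote the graph
obtained from $F$ by subdividing every edge once, so that
$K_{2,2}'=C_8$.

\begin{theorem}[Subdivisions of complete bipartite graphs]\label{thm:kst}
For fixed $2\le s\le t$ there are $c,C>0$ such that, for all large $n$,
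\[
 c\,2^n\sqrt{\frac{\ex(n,K_{s,t})}{\log n}}
 \le\ex(Q_n,K_{s,t}')\le
 C\,2^n\sqrt{\ex(n,K_{s,t})}.
\]
If $t>(s-1)!$, then
\[
 \ex(Q_n,K_{s,t}')=\Theta\bigl(n^{1-1/(2s)}2^n\bigr).
\]
\end{theorem}

Thus finding the exponent of $\ex(Q_n,K_{s,t}')$ is equivalent to finding
the exponent of $\ex(n,K_{s,t})$, including the open case $s=t=4$.

Chung's bound implies that, for fixed $k$ and large $n$, every
$k$-colouring of the edges of $Q_n$ contains a monochromatic $C_8$.  Let
$R(k)$ be the least $n$ with this property.

\begin{corollary}\label{cor:ramsey}
As $k\to\infty$, we have
$(\tfrac1{16}-o(1))k^4\le R(k)\le(\tfrac12+o(1))k^4$.
\end{corollary}

Combining our graphs with those of \cite{Conder,GM} also settles the
order of magnitude in the first sparse case of the girth problem.

\begin{corollary}\label{cor:girth}
The largest number of edges in a subgraph of $Q_n$ with no cycle of
length at most ten is $\Theta(n^{3/4}2^n)$.
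\end{corollary}

\smallskip
\noindent\textbf{Organization of the paper.}\par\nobreak
Section \ref{sec:construction} gives the refined construction and proves
Theorem \ref{thm:links}.  Section \ref{sec:criterion} shows that, inside
an edge-layer, the links detect every copy of $K_{s,t}'$.  Theorems
\ref{thm:layer} and \ref{thm:cube} are proved in Section
\ref{sec:optimality}.  Section \ref{sec:applications} contains the proofs
of Theorem \ref{thm:kst} and of the two corollaries, and Section
\ref{sec:conclusion} describes what remains open.

\smallskip
\noindent\textbf{Notation.}
We write $[n]=\{1,\dots,n\}$ and $\Z_q=\Z/q\Z$, and logarithms are
natural.  We abbreviate $S\cup\{a\}$ and $S\setminus\{a\}$ to $S+a$ and
$S-a$.  Distance means Hamming distance.  The vertices of $F'$ that come
from $F$ are its \emph{branch vertices}.  We use the
K\H{o}v\'ari--S\'os--Tur\'an bounds \cite{KST}
\begin{equation}\label{eq:kst}
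 \ex(n,K_{s,t})=O(n^{2-1/s}),\qquad
 \ex(n,C_4)\le\bigl(\tfrac12+o(1)\bigr)n^{3/2}.
\end{equation}

\section{Every link lies in the split}\label{sec:construction}

Fix an $(N,q)$-split $G$, with edges written as in
\eqref{eq:split-edge}.  Fix also a partition of $[n]$ into \emph{blocks}
$V_1,\dots,V_N$, and put $S_\beta=S\cap V_\beta$ for $S\subseteq[n]$.
The blocks may have more than $q$ elements.

Consider an edge $\{S,S+b\}$ of $Q_n$ with $b\in V_\beta\setminus S$.
Its \emph{trace} is the edge $\{S_\beta,S_\beta+b\}$ of the cube on
$V_\beta$.  The trace lies in an edge-layer of that cube with maximum
degree
\begin{equation}\label{eq:admissible}
 \max\bigl\{|S_\beta|+1,\ |V_\beta|-|S_\beta|\bigr\}.
\end{equation}
We call the edge \emph{admissible} if this number is at most $q$.

Edge-layers are bipartite.  By K\H{o}nig's edge-colouring theorem, each
edge-layer of the cube on $V_\beta$ with maximum degree at most $q$ has a
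proper edge-colouring with colours in $\Z_q$.  We choose one for each
such edge-layer and denote all of them by $\chi_\beta$.  Put
\[
 \sigma_\beta(S):=\sum_{\alpha\ne\beta}|S_\alpha|\,B(\alpha,\beta)\in\Z_q .
\]
This quantity does not depend on $S_\beta$, so it takes the same value at
both ends of an edge with direction in $V_\beta$.  We give the admissible
edge $\{S,S+b\}$ the colour
\begin{equation}\label{eq:colour}
 \chi_\beta\bigl(\{S_\beta,S_\beta+b\}\bigr)-\sigma_\beta(S).
\end{equation}

\begin{proposition}\label{prop:construction}
Let $1\le r\le n$ and $z\in\Z_q$, and let $H$ consist of the admissible
edges of $L_r(n)$ with colour $z$.  Then every link of $H$ is, apart from
isolated vertices, isomorphic to a subgraph of $G$.
\end{proposition}

\begin{proof}
Suppose that $H(X)$ has an edge $ab$.  The corresponding path lies in
$L_r(n)$, so there are two possibilities.  Either $|X|=r-2$ and
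$a,b\notin X$, or $|X|=r+1$ and $a,b\in X$.  Put $\varepsilon=1$ in the
first case and $\varepsilon=-1$ in the second.  The case is determined by
$|X|$, so it is the same for all edges of $H(X)$.

\smallskip
\noindent\emph{No link edge lies inside a block.}
Suppose that $a,b\in V_\beta$.  The traces of the two edges of the path
are distinct, lie in the same edge-layer, and share the vertex
$X_\beta\sd\{a,b\}$.  By \eqref{eq:colour}, both receive the value
$z+\sigma_\beta(X)$ under $\chi_\beta$.  This is impossible because
$\chi_\beta$ is proper.

\smallskip
\noindent\emph{The embedding.}
Now let $a\in V_\alpha$ and $b\in V_\beta$ with $\alpha\ne\beta$.  The
edge of the path with direction $b$ joins $X\sd\{a\}$ to $X\sd\{a,b\}$.
Its trace is
\[
 f_b:=\{X_\beta,\ X_\beta\sd\{b\}\},
\]
which does not depend on $a$.  We may therefore define, for every
non-isolated vertex $b$ of $H(X)$,
\[
 \varphi(b):=\Bigl(\beta,\
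 \varepsilon\bigl(\chi_\beta(f_b)-\sigma_\beta(X)-z\bigr)\Bigr),
 \qquad\text{where } b\in V_\beta .
\]
The non-isolated vertices in $V_\beta$ lie all outside $X$ or all inside
$X$.  Hence their edges $f_b$ belong to one edge-layer and share the
vertex $X_\beta$.  Since $\chi_\beta$ is proper, $\varphi$ is injective.

Finally, we have
$\sigma_\beta(X\sd\{a\})=\sigma_\beta(X)+\varepsilon B(\alpha,\beta)$.
The edge from $X\sd\{a\}$ to $X\sd\{a,b\}$ has colour $z$, so
\eqref{eq:colour} gives $\varphi(b)=(\beta,B(\alpha,\beta))$.  By
symmetry, $\varphi(a)=(\alpha,B(\beta,\alpha))$.  These two vertices are
adjacent in $G$ by \eqref{eq:split-edge}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:links}]
Since $n\le Nq$, we may choose blocks of size at most $q$, some of them
possibly empty.  Every edge is then admissible, and Proposition
\ref{prop:construction} applies to each of the $q$ colour classes.
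\end{proof}

\section{Subdivisions and the common-stem criterion}\label{sec:criterion}

Let $F$ be a graph without isolated vertices.  If $H\subseteq Q_n$ and
$H(X)$ contains $F$, then $H$ contains $F'$: the vertex $a$ is
represented by $X\sd\{a\}$, and the edge $ab$ is subdivided by
$X\sd\{a,b\}$.  We now prove the converse for complete bipartite graphs
inside an edge-layer.

\begin{lemma}\label{lem:paths}
Let $U$ and $W$ be $(r-1)$-sets that are the ends of a path of length
four in $L_r(n)$.  Then one of the following holds.
\begin{enumerate}
\item The sets $U$ and $W$ are at distance two, and the middle vertex of
the path contains $U\cap W$.
\item The sets $U$ and $W$ are at distance four, and every vertex of the
path is a subset of $U\cup W$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write the path as
\[
 U,\quad U+a,\quad U+a-b,\quad U+a-b+c,\quad W=U+a-b+c-d .
\]
Its vertices are distinct, so $b\ne a$, $c\ne b$ and $d\ne c$.  It
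follows that $b\in U$, that $a$ and $c$ are distinct elements outside
$U$, and that either $d=a$ or $d\in U-b$.  If $d=a$, then $W=U-b+c$ and
$U\cap W=U-b$, which gives (1).  Otherwise $W\setminus U=\{a,c\}$ and
$U\setminus W=\{b,d\}$, which gives (2).
\end{proof}

\begin{proposition}[The common-stem criterion]\label{prop:criterion}
Let $2\le s\le t$.  A subgraph $H$ of $L_r(n)$ contains $K_{s,t}'$ if and
only if some link of $H$ contains $K_{s,t}$.  In particular, $H$ is
$C_8$-free if and only if all its links are $C_4$-free.
\end{proposition}

\begin{proof}
One implication was noted above.  For the other, take a copy of
$K_{s,t}'$ in $H$ with branch vertices $U_1,\dots,U_s$ and
$W_1,\dots,W_t$.  These sets all have the same size, because any two are
joined by a path of even length.  Complementation is an automorphism of
$Q_n$ that takes edge-layers to edge-layers and preserves the collection
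of links.  We may therefore assume that the branch vertices have size
$r-1$.  Any two sets $U_i,U_j$ are joined by $t$ internally disjoint
paths of length four, with middle vertices $W_1,\dots,W_t$.

First suppose that some $U_i,U_j$ are at distance four, and put
$X=U_i\cup U_j$, so that $|X|=r+1$.  By Lemma \ref{lem:paths}, all $t$
paths consist of subsets of $X$.  Only two neighbours of $U_i$ in
$L_r(n)$ are subsets of $X$, so $s=t=2$ and the copy is an eight-cycle.
Its $r$-sets, in cyclic order, are $X-a_1,\dots,X-a_4$ with
$a_1,\dots,a_4$ distinct.  The vertex between two consecutive ones must
be their intersection.  Hence $a_1a_2a_3a_4$ is a four-cycle in $H(X)$.

Otherwise every pair $U_i,U_j$ is at distance two.  By Lemma
\ref{lem:paths}, the $(r-2)$-set $U_i\cap U_j$ lies in every $W_k$.  It
therefore equals $X:=W_1\cap W_2$.  Thus each branch vertex has the form
$X+a$.  The vertex subdividing the edge between $X+a$ and $X+b$ must be
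their union $X+a+b$.  Hence $H(X)$ contains $K_{s,t}$.
\end{proof}

\section{Why the construction is asymptotically optimal}\label{sec:optimality}

We first give a $C_4$-free split with asymptotically as many edges as
\eqref{eq:kst} allows.  We then prove matching bounds in an edge-layer
and pass to the whole cube.

\subsection{A split with no four-cycle}

The following lemma is a coordinate version of a construction in
\cite{TT}.

\begin{lemma}\label{lem:c4split}
For every odd prime $p$ there is a $C_4$-free $(p^3,p)$-split.
\end{lemma}

\begin{proof}
Fix a non-square $\delta\in\F_p$.  For $u,v\in\F_p^2$, put
\[
 \langle u,v\rangle:=(u_1v_1-\delta u_2v_2)+(u_1v_2-u_2v_1).
\]
This bilinear form satisfies
\begin{equation}\label{eq:form}
 \langle u,v\rangle=\langle v,u\rangle=0
 \quad\Longrightarrow\quad u=0\ \text{ or }\ v=0 .
\end{equation}
Indeed, adding and subtracting the two equations shows that both
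bracketed terms vanish.  If $u\ne0$, the second term gives $v=\lambda u$
for some $\lambda$.  The first then gives
$\lambda(u_1^2-\delta u_2^2)=0$, so $\lambda=0$.

Index the parts by the pairs
$\alpha=(y_\alpha,t_\alpha)\in\F_p^2\times\F_p$, and define the edges by
\eqref{eq:split-edge} with
\[
 B(\alpha,\beta):=\langle y_\alpha,y_\beta\rangle+t_\alpha .
\]
Suppose that a four-cycle visits the parts
$\alpha,\beta,\alpha',\beta'$ in this order.  Only one edge joins any two
parts, so $\alpha\ne\alpha'$ and $\beta\ne\beta'$.  Put
$u=y_\alpha-y_{\alpha'}$ and $v=y_\beta-y_{\beta'}$.  The two cycle edges
at the vertex in part $\beta$ give $B(\alpha,\beta)=B(\alpha',\beta)$,
and similarly $B(\alpha,\beta')=B(\alpha',\beta')$.  That is,
\[
 \langle u,y_\beta\rangle=t_{\alpha'}-t_\alpha
 =\langle u,y_{\beta'}\rangle .
\]
Hence $\langle u,v\rangle=0$.  Also $u\ne0$, since otherwise
$t_\alpha=t_{\alpha'}$ and $\alpha=\alpha'$.  The other two vertices of
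the cycle give $\langle v,u\rangle=0$ and $v\ne0$ in the same way.  This
contradicts \eqref{eq:form}.
\end{proof}

\subsection{One edge-layer}

\begin{proof}[Proof of Theorem \ref{thm:layer}]
Put $m=\max\{r,n-r\}$, so that $n/2\le m\le n$.

\smallskip
\noindent\emph{The lower bound.}
Fix $\eta>0$.  For large $n$, the prime number theorem gives an odd prime
$p$ with
\[
 (1+\eta)m^{1/4}\le p\le(1+2\eta)m^{1/4}.
\]
We apply Section \ref{sec:construction} to the split of Lemma
\ref{lem:c4split}, with $q=p$ and with $p^3$ blocks of sizes as equal as
possible.

Choose an edge $\{S,S+b\}$ of $L_r(n)$ uniformly at random, and condition
on its direction $b\in V_\beta$.  Write $M=|V_\beta|$, so that
$M=n/p^3+O(1)=\Theta(n^{1/4})$.  The set $S$ is a uniform $(r-1)$-subset
of $[n]-b$.  Thus $|S_\beta|$ is hypergeometric, with mean $Mr/n+O(1)$
and variance at most $M$.  By Chebyshev's inequality, with probability
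$1-o(1)$ the number in \eqref{eq:admissible} is at most
\[
 \frac{Mm}{n}+O(M^{2/3})
 =\bigl(1+o(1)\bigr)\frac{m}{p^3}
 \le\frac{1+o(1)}{(1+\eta)^4}\,p<p .
\]
Hence a proportion $1-o(1)$ of the edges are admissible, and some colour
class has at least $(1-o(1))e(L_r(n))/p$ edges.  This class is $C_8$-free
by Propositions \ref{prop:construction} and \ref{prop:criterion}.
Letting $\eta\to0$ proves the lower bound.

\smallskip
\noindent\emph{The upper bound.}
Complementation takes $L_r(n)$ to $L_{n+1-r}(n)$, so we may assume that
$r\le(n+1)/2$.  Then $k:=n-r+2=(1+o(1))m$.  Let $H\subseteq L_r(n)$ be
$C_8$-free with $\theta\,e(L_r(n))$ edges.  The $r$-sets have average
degree $\theta r$ in $H$.  Each path of length two centred at an $r$-set
corresponds to an edge of a link $H(X)$ with $|X|=r-2$.  Such a link is
$C_4$-free and has at most $k$ non-isolated vertices.  By convexity,
\[
 \binom nr\binom{\theta r}2
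 \le\binom n{r-2}\ex(k,C_4)
 =\binom nr\frac{r(r-1)}{k(k-1)}\,\ex(k,C_4).
\]
Now \eqref{eq:kst} gives $\theta(\theta-1/r)\le(1+o(1))k^{-1/2}$, and so
\[
 \theta\le\frac1r+\bigl(1+o(1)\bigr)m^{-1/4}.
\]
The term $1/r$ is $o(m^{-1/4})$ by hypothesis.
\end{proof}

\subsection{The whole cube}

Distinct edge-layers whose indices have the same parity share no
vertex.  Taking the better parity shows that, for every connected graph
$F$,
\begin{equation}\label{eq:alternate}
 \ex(Q_n,F)\ge\frac12\sum_{r=1}^n\ex\bigl(L_r(n),F\bigr).
\end{equation}
For upper bounds, let $H$ be a spanning subgraph of $Q_n$ with average
degree $d$, so that $e(H)=2^{n-1}d$.  A path of length two with centre
$W$ and directions $a,b$ corresponds to the edge $ab$ of
$H(W\sd\{a,b\})$.  Therefore
\begin{equation}\label{eq:link-count}
 \sum_{X\subseteq[n]}e\bigl(H(X)\bigr)
 =\sum_{W\subseteq[n]}\binom{\deg_H(W)}2\ge2^n\binom d2 .
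\end{equation}
This is the count behind Chung's bound.  To obtain the constant
$2^{-1/4}$, we also use eight-cycles that involve two different links.

\begin{lemma}\label{lem:squares}
A $C_8$-free subgraph $H$ of $Q_n$ contains at most $e(H)/2$ four-cycles.
\end{lemma}

\begin{proof}
Form a graph $A$ on the edge set of $H$ by joining two edges when they
are opposite in a four-cycle of $H$.  The number of edges of $A$ is twice
the number of four-cycles.  Adjacent vertices of $A$ are edges with the
same direction, and contracting that direction embeds each component of
$A$ in $Q_{n-1}$.  Hence $A$ is bipartite.

If $e_1e_2e_3e_4$ were a path in $A$, the ends of these four edges would
lie on two disjoint paths of length three in $H$.  Together with $e_1$
and $e_4$, those paths would form an eight-cycle.  So $A$ has no path
with three edges.  Being bipartite, it is a forest, and $e(A)\le e(H)$.
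\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cube}]
\emph{The lower bound.}
The edge-layers with $|r-n/2|\le n^{2/3}$ contain a proportion $1-o(1)$
of the edges of $Q_n$.  Theorem \ref{thm:layer} holds for every sequence
$r(n)$ in this range, and hence uniformly in it.  By
\eqref{eq:alternate},
\[
 \ex(Q_n,C_8)\ge\bigl(\tfrac12-o(1)\bigr)(n/2)^{-1/4}\,n2^{n-1}
 =\bigl(2^{-3/4}-o(1)\bigr)n^{3/4}2^{n-1}.
\]

\smallskip
\noindent\emph{The upper bound.}
Let $H$ be a $C_8$-free spanning subgraph of $Q_n$ with average degree
$d$.  Let $D$ be the average degree of $b$ in $H(X)$ over all pairs
$(X,b)$.  By \eqref{eq:link-count},
\begin{equation}\label{eq:dD}
 d(d-1)\le nD .
\end{equation}
Let $P$ be the total number of paths of length two in the links.
Convexity gives $P\ge n2^n\binom D2$.

A path $a,b,a'$ in $H(X)$ gives the path
\[
 U=X\sd\{a\},\quad X\sd\{a,b\},\quad X\sd\{b\},\quad
 X\sd\{a',b\},\quad W=X\sd\{a'\}
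\]
in $H$.  We call it a \emph{detour} of the pair $\{U,W\}$, with direction
$b$.  Its interior vertices differ from $U$ in coordinate $b$ and agree
with $U$ outside $\{a,a',b\}$.  Two detours of the same pair with
different directions would thus form an eight-cycle.  So all detours of a
pair have the same direction.  Since $X$ is one of the two common
neighbours of $U$ and $W$ in $Q_n$, a pair has at most two detours.

If a pair has two detours, their interior vertices form a four-cycle of
$H$.  The pair is determined by this four-cycle, one of its two
diagonals, and $b$.  By Lemma \ref{lem:squares}, at most $n\,e(H)$ pairs
have two detours.  There are $2^{n-1}\binom n2$ pairs at distance two in
all, so
\[
 n2^n\binom D2\le P\le2^{n-1}\binom n2+n2^{n-1}d .
\]
Thus $D(D-1)\le n/2+d$.  Since $d\le n$, we get $D=O(\sqrt n)$, and
\eqref{eq:dD} gives $d=O(n^{3/4})$.  It follows that
$D\le(1+o(1))\sqrt{n/2}$.  A second application of \eqref{eq:dD} gives
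$d\le(2^{-1/4}+o(1))n^{3/4}$.
\end{proof}

\section{Applications}\label{sec:applications}

\subsection{Subdivisions of complete bipartite graphs}

Suppose that there is a $K_{s,t}$-free $(N,q)$-split with $Nq\ge n$.
Theorem \ref{thm:links}, Proposition \ref{prop:criterion} and
\eqref{eq:alternate} then give
\begin{equation}\label{eq:split-bound}
 \ex(Q_n,K_{s,t}')\ge\frac{n2^{n-1}}{2q}.
\end{equation}
To construct such a split, it is enough to find a $K_{s,t}$-free graph
with $N$ disjoint parts of size at most $q$, any two of which are joined
by at least one edge.  We can then delete the surplus edges and add
isolated vertices.  We give one random and one algebraic construction;
compare \cite{AM,BTT}.

\begin{lemma}\label{lem:random}
Fix $2\le s\le t$.  For large $n$ there is a $K_{s,t}$-free
$(N,q)$-split with
\[
 N=\left\lfloor\sqrt{\frac{\ex(n,K_{s,t})}{12\log n}}\right\rfloor,
 \qquad q=\left\lceil\frac{6n}{N}\right\rceil .
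\]
\end{lemma}

\begin{proof}
Put $m=\ex(n,K_{s,t})$ and $D=\lceil m/n\rceil$.  Note that
$n-1\le m=O(n^{2-1/s})$, so $N\to\infty$ and $D/N\to0$.  Take a bipartite
$K_{s,t}$-free graph with $n$ vertices and $m_0\ge m/2$ edges.  Replace
each vertex $v$ of degree greater than $D$ by $\lceil\deg(v)/D\rceil$
copies, and divide its edges among them so that each copy has degree at
most $D$.  The resulting bipartite graph has between $n$ and $3n$
vertices.  Two copies of one vertex are nonadjacent and have no common
neighbour, whereas $K_{s,t}$ has diameter two.  Hence the graph is still
$K_{s,t}$-free.

Assign the vertices to $N$ parts independently and uniformly.  Fix
distinct parts $\alpha,\beta$, and select the left vertices assigned to
$\alpha$ and the right vertices assigned to $\beta$.  Each vertex is
selected independently with probability $1/N$.  The expected number of
edges with both ends selected is $\mu=m_0/N^2\ge6\log n$.  The expected
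number $\Delta$ of unordered pairs of such edges that share a vertex is
at most $m_0D/N^3\le\mu/2$.  By Janson's inequality
\cite[Section~2.2]{JLR}, the probability that there is no such edge is at
most $e^{-\mu+\Delta}\le n^{-3}$.  Thus, with probability $1-o(1)$, every
two parts are joined.

Each part has expected size between $n/N$ and $3n/N$, and $n/N$ is at
least a fixed positive power of $n$.  By Chernoff's inequality, with
probability $1-o(1)$ every part has at most $q$ vertices.
\end{proof}

For the algebraic construction we use the projective norm graphs of Alon,
R\'onyai and Szab\'o \cite{ARS}.  Let $s\ge3$, let $k$ be a prime power,
and let $\Nm\colon\F_{k^{s-1}}\to\F_k$ be the norm.  The vertex set is
$\F_{k^{s-1}}\times\F_k^\times$, and distinct vertices $(u,x)$ and
$(v,y)$ are adjacent when $\Nm(u+v)=xy$.  They proved that this graph
contains no $K_{s,(s-1)!+1}$.

\begin{lemma}\label{lem:norm}
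Let $s\ge3$ and $t>(s-1)!$, and let $h\ge2$ be a power of two.  There is
a $K_{s,t}$-free $(N,2h)$-split with $N=h^{2s-2}(h-1)/2$.
\end{lemma}

\begin{proof}
Take the projective norm graph with $k=h^2$.  Let $K_-$ and $K_+$ be the
subgroups of $\F_k^\times$ of orders $h-1$ and $h+1$.  These orders are
coprime, so $K_-K_+=\F_k^\times$.  Partition $\F_{k^{s-1}}$ into two sets
$A,A'$ of equal size.

Call the sets $\{u\}\times xK_-$ with $u\in A$ \emph{left classes}, and
the sets $\{v\}\times yK_+$ with $v\in A'$ \emph{right classes}.  There
are at least $N$ classes of each kind, and they are pairwise disjoint.
In characteristic two, $u\ne v$ implies $u+v\ne0$.  Hence
\[
 \Nm(u+v)\in\F_k^\times=(xK_-)(yK_+),
\]
so every left class is joined to every right class.  We form $N$ disjoint
parts, each the union of one left class and one right class.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:kst}]
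If $H\subseteq Q_n$ is $K_{s,t}'$-free, then all its links are
$K_{s,t}$-free.  By \eqref{eq:link-count}, its average degree $d$
satisfies $\binom d2\le\ex(n,K_{s,t})$.  This proves the general upper
bound, and \eqref{eq:kst} then gives $O(n^{1-1/(2s)}2^n)$.  The general
lower bound follows from Lemma \ref{lem:random} and
\eqref{eq:split-bound}.

Now let $t>(s-1)!$.  If $s=2$, we use Lemma \ref{lem:c4split} with a
prime between $n^{1/4}$ and $2n^{1/4}$.  If $s\ge3$, we use Lemma
\ref{lem:norm} with the least power of two satisfying $h^{2s}\ge2n$.  In
both cases $Nq\ge n$ and $q=O(n^{1/(2s)})$, so \eqref{eq:split-bound}
gives $\Omega(n^{1-1/(2s)}2^n)$.
\end{proof}

\subsection{Ramsey numbers and girth}

\begin{proof}[Proof of Corollary \ref{cor:ramsey}]
Let $p$ be the largest prime not exceeding $k/2$, and let $n\le p^4$.  By
Lemma \ref{lem:c4split}, Theorem \ref{thm:links} and Proposition
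\ref{prop:criterion}, each edge-layer of $Q_n$ has a $p$-colouring with
no monochromatic $C_8$.  Use one set of $p$ colours on the odd
edge-layers and another on the even ones.  A monochromatic cycle must lie
in a single edge-layer, so $R(k)>p^4=(\frac1{16}-o(1))k^4$.

Conversely, for $n=R(k)-1$, some $C_8$-free colour class has at least
$n2^{n-1}/k$ edges.  Since $n\to\infty$ with $k$, Theorem \ref{thm:cube}
gives $n/k\le(2^{-1/4}+o(1))n^{3/4}$.  Hence $n\le(\frac12+o(1))k^4$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:girth}]
The upper bound follows from Theorem \ref{thm:cube}.  The $C_8$-free
graph $H$ constructed for that theorem lies in alternate edge-layers.  It
is therefore $C_4$-free, because two sets of the same size have at most
one common neighbour in an edge-layer.

By \cite{Conder} and \cite{GM}, there is an absolute constant $c>0$ such
that $Q_n$ has a $C_6$-free subgraph and a $C_{10}$-free subgraph, each
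with at least $c\,e(Q_n)$ edges.  Apply independent uniformly random
automorphisms of $Q_n$ to these two graphs, and intersect both images
with $H$.  The cube is edge-transitive, so the intersection has at least
$c^2e(H)$ edges in expectation.  It is bipartite and has no cycle of
length $4$, $6$, $8$ or $10$.
\end{proof}

\section{Concluding remarks}\label{sec:conclusion}

\subsection{The constant in the whole cube}

We do not know whether the ratio $\ex(Q_n,C_8)/(n^{3/4}2^{n-1})$
converges.  By Theorem \ref{thm:layer}, the constant $2^{-3/4}$ is best
possible for subgraphs of alternate edge-layers.  A denser construction
must use adjacent edge-layers, where Proposition \ref{prop:criterion} no
longer applies.  For example, a cycle whose successive directions are
$a,b,c,d,a,b,c,d$ does not come from a four-cycle in a link.

\subsection{Longer cycles}

Chung \cite{Chung} proved that
$\ex(Q_n,C_{4k})=O(n^{1/2+1/(2k)}2^n)$ for every $k\ge2$.  Theorem
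\ref{thm:links} applies to any split, so it can be used to exclude
$C_{2k}$ from all links.  For $k\ge3$ this does not exclude $C_{4k}$,
even inside an edge-layer.  The six triples
\[
 abc,\quad a'bc,\quad a'b'c,\quad a'b'c',\quad ab'c',\quad abc',
\]
together with the intersections of cyclically consecutive ones, form a
twelve-cycle in $L_3(n)$ that does not come from a six-cycle in a link.
Our method leaves open whether $\ex(Q_n,C_{12})$ has order $n^{2/3}2^n$.

\end{document}
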